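\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\TT}{\mathcal T}
\newcommand{\n}{\mathfrak n}
\newcommand{\x}{\mathbf x}
\newcommand{\uu}{\mathbf u}
\newcommand{\vv}{\mathbf v}
\newcommand{\ii}{\mathbf i}
\newcommand{\bb}{\mathbf b}
\newcommand{\bxi}{\boldsymbol\xi}

\begin{document}
\title{Quadratic forms and linear equations in primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a quadratic form with integer coefficients and of rank at least $7$, and let $\psi_1,\ldots,\psi_k$ be any number of pairwise non-proportional linear forms. Subject only to local conditions, we prove that $f(\x)=N$ has integral solutions at which all the $\psi_j(\x)$ are prime. The form may be definite, in which case $N$ is taken to be large. As a consequence, a quadratic equation together with $R$ linear equations in general position can be solved in $R+7$ primes.
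\end{abstract}

\maketitle

\section{Introduction}

Hua \cite{Hua} proved in 1938 that every large integer congruent to $5$ modulo $24$ is a sum of five squares of primes. For a general quadratic form $f$ with integer coefficients, the prime solutions of
\begin{align}\label{quad}f(x_1,\ldots,x_s)=N\end{align}
were counted by Liu \cite{Liu}, who needed $s\ge 10$ and a rank condition. Zhao \cite{Z1} treated all forms of rank at least $9$. Generic forms were handled by Green \cite{Green} when $s=8$ and by Pei \cite{Pei} when $s=7$. Green and Peluse \cite{GP} have recently shown that every large $N\equiv 4\pmod{24}$ is a sum of four squares of primes. For translation invariant forms, zeros in dense sets of primes were found by Zhao \cite{Z2} and by Pei, Tan, Zhang and Zhao \cite{PTZZ}.

In all these results there are as many prime conditions as variables. The linear theory has no such restriction. By the work of Green, Tao and Ziegler \cite{GT2,GT3,GTZ}, any number of pairwise non-proportional linear forms take prime values simultaneously, unless there is a local obstruction. In particular, $R$ linear equations in general position can be solved in $R+2$ primes. The conjectures of Bourgain, Gamburd and Sarnak \cite{BGS} lead one to expect the same behaviour on the quadric \eqref{quad}, where their sieve produces almost primes. The circle method gives prime solutions to general systems of equations (see Cook and Magyar \cite{CM} and Yamagishi \cite{Y}), but under rank conditions which grow with the number of equations.

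We prove the local-global principle for arbitrarily many linear forms on every quadric of rank at least $7$. No genericity is assumed, and $f$ may be definite or singular. We allow shifts $\bxi$ and $c_j$ for the sake of the applications. On a first reading one may take $\bxi$, $c_j$ and $\gamma_j$ to be zero.

\begin{theorem}\label{theorem1}
Let $f(x_1,\ldots,x_s)$ be a quadratic form with integer coefficients and of rank at least $7$. Let $\psi_1,\ldots,\psi_k$ be nonzero linear forms with integer coefficients, no two of which are proportional. Let $\varepsilon>0$ and $\bxi\in\Q^s$, and let $\x_0\in\R^s$ and $\gamma_1,\ldots,\gamma_k\in\R$ satisfy
\begin{align}\label{realcond}\nabla f(\x_0)\ne\mathbf 0,\qquad \psi_j(\x_0)+\gamma_j>0\quad(1\le j\le k).\end{align}
Then there are $\eta,C>0$ such that the following holds for all large $X$. Let $N,c_1,\ldots,c_k$ be rational numbers with
\[|N-f(\x_0)X^2|\le\eta X^2,\qquad |c_j-\gamma_jX|\le\eta X\quad(1\le j\le k).\]
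Suppose that for every prime $p$ there is $\x\in\bxi+\Z_p^s$ with
\begin{align}\label{localcond}f(\x)=N,\qquad \psi_j(\x)+c_j\in\Z_p^\times\quad(1\le j\le k).\end{align}
Then there are at least
\[X^{s-2}\exp\big(-(\log\log X)^C\big)\]
vectors $\x\in\bxi+\Z^s$ with $f(\x)=N$ and $|\x-X\x_0|\le\varepsilon X$ for which the numbers $\psi_1(\x)+c_1,\ldots,\psi_k(\x)+c_k$ are all prime.
\end{theorem}

Proportional forms are excluded for the same reason as in \cite{GT2}: they would lead to the twin prime problem.

\begin{corollary}\label{cor1}
Let $f$ and $\psi_1,\ldots,\psi_k$ be as in Theorem \ref{theorem1}, and let $c_1,\ldots,c_k$ be fixed integers. Call an integer $N$ admissible if \eqref{localcond} is soluble in $\Z_p^s$ for every $p$.

\noindent{\rm(i)} Suppose that $f$ is positive definite and that the $\psi_j$ are all positive at some real point. Then every large admissible $N$ has a representation \eqref{quad} in integers with all the $\psi_j(\x)+c_j$ prime.

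\noindent{\rm(ii)} Suppose that $f$ is indefinite and that $N$ is admissible. Then the integral points at which all the $|\psi_j(\x)+c_j|$ are prime are Zariski dense in the quadric \eqref{quad}.
\end{corollary}

For example, for any $k$, every large admissible $N$ is the sum of the squares of the coefficients of an integral sextic polynomial which takes prime values at $1,2,\ldots,k$.

\begin{corollary}\label{cor2}
Let $k\ge R+7$, and let $\mathsf A$ be an $R\times k$ integer matrix of rank $R$. Suppose that every nonzero vector in its row space has at least three nonzero entries. Let $G$ be an integral quadratic form in $k$ variables which is nonsingular on $\ker\mathsf A$. Let $\mathbf y_0\in\R^k$ have positive coordinates, with $\nabla G(\mathbf y_0)$ outside the row space of $\mathsf A$. Then there is $\eta>0$ such that, for large $X$, the system
\[G(p_1,\ldots,p_k)=N,\qquad \mathsf A\mathbf p=\mathbf m\]
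is soluble in primes whenever $|N-G(\mathbf y_0)X^2|\le\eta X^2$, $|\mathbf m-X\mathsf A\mathbf y_0|\le\eta X$, and it is soluble in $p$-adic units for every $p$.
\end{corollary}

The proof of Theorem \ref{theorem1} combines the arithmetic of quaternions, the sieve, and the Gowers uniformity of the primes. The obstacle is clearest for a definite form. In the linear theory, one removes a prime condition by Cauchy's inequality, moving along a line on which the corresponding form is constant. An ellipsoid contains no lines. One can use instead the rotations which fix $\psi_1$, but then each of the other forms is replaced by two different forms, and no progress is made.

The new feature of our argument is a family of rotations for which this process terminates. We split off from $f$ the norm of a quaternion $w$, so that $\psi_j$ is described by a quaternion $\ell_j$, and rotations act by $\ell\mapsto A\ell B$. If $\rho_1,\ldots,\rho_m$ are maps of this kind, then the product
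\begin{align}\label{word}\rho_1(\ell_{i_1})\rho_2(\ell_{i_2})\cdots\rho_m(\ell_{i_m})\end{align}
is again a map of this kind in each of its $m$ arguments. We arrange that all the forms created by Cauchy's inequality are words like \eqref{word}. Every copy of $\psi_t$ contains the letter $t$. Hence, by varying each $\rho_r$ while keeping $\rho_r(\ell_t)$ fixed, we can remove all these copies together. The forms which remain are words of length $2m$.

In Section 2 we enlarge the system to $J\ge k$ forms, and we define in \eqref{defT} an average $\TT(\lambda_1,\ldots,\lambda_J)$ over solutions of \eqref{quad} in which the $j$th form carries the weight $\lambda_j$. The theorem follows from two estimates. The first concerns local models $\Lambda_j^\sharp$ for the primes, which are given in \eqref{defLambda}.

\begin{proposition}\label{propmain}
We have $\TT(\Lambda_1^\sharp,\ldots,\Lambda_J^\sharp)\gg1$.
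\end{proposition}

The second shows that $\TT$ is controlled by Gowers norms. The progressions $P_j$ and the sieve majorant $\nu$ are given in \eqref{defP} and \eqref{defnu}.

\begin{proposition}\label{propgowers}
For $1\le j\le J$, let $\lambda_j$ be a real function supported on $P_j$ with $|\lambda_j|\le\nu$. Suppose that there are an index $j_0$ and constants $\delta_r>0$ such that
\begin{align}\label{uniform}\|\lambda_{j_0}\|_{U^r}\ll_r\exp\big(-(\log X)^{\delta_r}\big)\qquad(r\ge2).\end{align}
Then $\TT(\lambda_1,\ldots,\lambda_J)\ll(\log\log X)^{-2J-1}$.
\end{proposition}

Several ingredients come from earlier work. The idea of looking only at solutions for which a norm has abnormally many prime factors is taken from Green and Peluse \cite{GP}, who use Gaussian integers and who also describe simultaneous work of others. Cauchy's inequality relative to a sieve majorant is due to Green and Tao \cite{GT1}. Words with a variable letter recall the Hales--Jewett theorem \cite{HJ}, and the use of a box norm to remove many functions at once is familiar from the hypergraph approach to Szemer\'edi's theorem \cite{FR}. The deep input on primes is Leng's estimate \cite{Leng}, stated as Lemma \ref{lemmaleng}.

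As in \cite{GP}, our solutions are special, and we do not obtain an asymptotic formula. The argument also does not reach ranks $5$ and $6$.

Section 2 contains the construction of $\TT$. In Section 3 we prove Proposition \ref{propmain} and evaluate the correlations of $\nu$. Proposition \ref{propgowers} occupies Sections 4 and 5, and the theorem and its corollaries are deduced in Section 6.

We write $e(z)=e^{2\pi iz}$ and $\LL=\log\log X$. Implied constants may depend on $f$, $\psi_j$, $\bxi$, $\x_0$, $\gamma_j$ and $\varepsilon$, but not on $X$, $N$ or $c_j$. We use $\sigma(n)$ for the sum of the divisors of $n$. We put $\vartheta(n)=\log n$ if $n$ is prime and $\vartheta(n)=0$ otherwise. The symbols $\PP$ and $\EE$ denote probability and expectation.

Let $\HH\cong\Q^4$ be the rational Hamilton quaternions, and let $\OO\cong\Z^4$ be the ring of those with integer coordinates. We put $\langle a,b\rangle=\mathrm{Re}(a\bar b)$, so that
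\begin{align}\label{adjoint}\langle\ell,\bar Ay\bar B\rangle=\langle A\ell B,y\rangle.\end{align}
Two nonzero quaternions are proportional if their quotient is rational. By Jacobi's theorem, $\OO$ has at most $8\sigma(n)$ elements of norm $n$, with equality for odd $n$.

\section{Preparations}

We adjoin forms $\psi_{k+1},\ldots,\psi_J$ so that $\psi_1,\ldots,\psi_J$ are pairwise non-proportional and span the space of linear forms. We put $c_j=0$ for $j>k$. The extra forms serve only to impose congruences and inequalities.

\begin{lemma}\label{lemmanormal}
After replacing $(f,N)$ by $(-f,-N)$ if necessary, there are positive integers $\kappa,E$ and a linear isomorphism $\tau:\Q^s\to\HH\times\Q^{s-4}$ with the following properties. The map $\tau$ sends $\bxi+\Z^s$ into $\OO\times\Z^{s-4}$, and for $(w,\uu)=\tau(\x)$ we have
\[\kappa f(\x)=F_0(w,\uu):=|w|^2+\sum_{i=1}^{s-4}d_iu_i^2,\qquad E\psi_j(\x)=\langle\ell_j,w\rangle+\bb_j\cdot\uu.\]
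Here the $d_i$ are integers with $d_1d_2d_3\ne0$, the $\ell_j\in\OO$ are nonzero and pairwise non-proportional, and the first three coordinates of each $\bb_j\in\Z^{s-4}$ are nonzero.
\end{lemma}
\begin{proof}
We may assume that $f$ has at least four positive eigenvalues. By the Hasse--Minkowski theorem, a rational form of rank at least $4$ which takes a positive value represents $1$. Four applications give an orthogonal basis $\vv_1,\ldots,\vv_s$ with $f(\vv_i)=1$ for $i\le4$ and $f(\vv_i)\ne0$ for $i\le7$.

Write $\Q^s=V_1\oplus V_0$, where $V_0$ is the radical. The connected group $\mathrm{SO}(V_1)\ltimes\mathrm{Hom}(V_1,V_0)$ acts by isometries, and its rational points are Zariski dense by the Cayley parametrization. Over $\mathbb C$, Witt's theorem shows that it is transitive on each quadric $f=c\ne0$ and on the nondegenerate planes. Hence none of the polynomials
\[\psi_j(g\vv_i)\quad(i\le7),\qquad \psi_j(g\vv_1)\psi_{j'}(g\vv_2)-\psi_j(g\vv_2)\psi_{j'}(g\vv_1)\quad(j\ne j')\]
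vanishes identically on the group. We choose a rational $g$ at which they are all nonzero, take coordinates in the basis $g\vv_i$, and clear denominators.
\end{proof}

We identify $\OO\times\Z^{s-4}$ with $\Z^s$. By \eqref{localcond}, the numbers $\kappa N$, $\psi_j(\bxi)+c_j$ ($j\le k$) and $Ec_j$ are integers. Put
\[\Psi_j(w,\uu)=\langle\ell_j,w\rangle+\bb_j\cdot\uu+Ec_j.\]
Let $p_1$ be a large constant integer and let $M=\prod_{p\le p_1}p^{p_1}$. We may assume that $M$ is divisible by any fixed nonzero integer determined by the data in Lemma \ref{lemmanormal}, and in particular by each $|\ell_j|^2$. For a polynomial $F$ and a compact open set $U\subseteq\Z_p^s$, the $p$-adic density of $F=\kappa N$ in $U$ is
\begin{align}\label{density}\lim_{t\to\infty}p^t\,\mathrm{vol}\{\vv\in U:\ F(\vv)\equiv\kappa N\ (\mathrm{mod}\ p^t)\}.\end{align}

\begin{lemma}\label{lemmasmall}
There is $\vv_*\in\tau(\bxi+\Z^s)$ such that $\Psi_j(\vv_*)/E$ is coprime to $M$ for $j\le k$, and such that for each $p\mid M$ the density of $F_0=\kappa N$ in $\vv_*+M\Z_p^s$ is $\gg1$.
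\end{lemma}
\begin{proof}
Let $p\mid M$. We claim that \eqref{localcond} has a solution with $|\nabla f(\x)|_p\gg1$. As $f$ has rank at least $5$, we can fix $\mathbf h_0\in p\Z_p^s$ with $f(\mathbf h_0)=0$ and $\nabla f(\mathbf h_0)\ne\mathbf0$. Let $\x$ satisfy \eqref{localcond}. If $|\nabla f(\x)|_p$ is small enough in terms of $\mathbf h_0$, then by Hensel's lemma the polynomial
\[f(\x+\mathbf h)-N=f(\mathbf h)+\nabla f(\x)\cdot\mathbf h\]
has a zero $\mathbf h$ close to $\mathbf h_0$. Then $\x+\mathbf h$ is a solution of the required kind. We now approximate these solutions modulo $M$ by one element of $\bxi+\Z^s$, and let $\vv_*$ be its image. The bound for the density follows from Hensel's lemma.
\end{proof}

For a small constant $\varepsilon_1>0$, define the arithmetic progressions
\begin{align}\label{defP}P_j=\{n\equiv\Psi_j(\vv_*)\ (\mathrm{mod}\ M):\ |n-Ec_j-EX\psi_j(\x_0)|\le\varepsilon_1X\}.\end{align}
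Suppose that $\vv\in\Z^s$ and $\Psi_j(\vv)\in P_j$ for all $j$. Then $\vv\equiv\vv_*$ modulo $M/\Delta$, where $\Delta$ is a fixed nonzero $s\times s$ minor of the linear parts of the $\Psi_j$. Since $p_1$ is large and $\varepsilon_1$ is small, it follows that
\begin{align}\label{recover}\vv=\tau(\x)\quad\text{with}\quad\x\in\bxi+\Z^s,\quad|\x-X\x_0|\le\varepsilon X.\end{align}
If $j\le k$ and $n\in P_j$, then $n/E$ is an integer coprime to $M$. By \eqref{realcond}, for small $\eta$ it satisfies $X\ll n/E\le Y$, where $Y\asymp X$ is a suitable integer.

Put $z_1=\exp((\log Y)^{1/10})$ and
\[\Lambda^\sharp(n)=\big(1-\chi(n)n^{\beta_0-1}\big)\prod_{p<z_1}\Big(1-\frac1p\Big)^{-1}1_{p\nmid n}.\]
Here $\chi$ is the real primitive character of conductor $q_0\le z_1$ whose $L$-function has a real zero $\beta_0>1-c/\log z_1$, with $c$ a small absolute constant. If there is no such character, we omit the first factor and put $q_0=1$. Otherwise let $p_0$ be the largest prime factor of $q_0$. Since $L(1,\chi)\neq0$, we have $q_0\to\infty$ with $X$. Thus $p_0\to\infty$ and $p_0\,\|\,q_0$.

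The next result is due to Leng \cite[Theorem 6]{Leng}; see also \cite[Proposition 4.6]{MTW}. It rests on the inverse theorem of Leng, Sah and Sawhney \cite{LSS}.

\begin{lemma}\label{lemmaleng}
For every $r\ge2$ there is $\delta_r>0$ such that the von Mangoldt function satisfies $\|\Lambda-\Lambda^\sharp\|_{U^r[Y]}\ll_r\exp(-(\log Y)^{\delta_r})$.
\end{lemma}

For $j\le k$ we define
\begin{align}\label{defLambda}\Lambda_j(n)=1_{P_j}(n)\vartheta(n/E),\qquad\Lambda_j^\sharp(n)=1_{P_j}(n)\Lambda^\sharp(n/E),\end{align}
and for $j>k$ we put $\Lambda_j=\Lambda_j^\sharp=1_{P_j}$. Gowers norms of functions supported on $P_j$ are taken in $\Z/\mathfrak p\Z$, where $\mathfrak p$ is a prime in $[C_1X,2C_1X]$ and $C_1$ is a large constant. Higher prime powers contribute a negative power of $X$ to these norms. Dilation by $E$ preserves them, and multiplication by $1_{P_j}$ costs a factor $O(\log X)$ by Fourier expansion. Hence, with smaller constants $\delta_r$,
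\begin{align}\label{diffuniform}\Lambda_j-\Lambda_j^\sharp\ \text{ satisfies \eqref{uniform}}.\end{align}

We now fix the parameters
\begin{align}\label{parameters}m_0=J^{2^J},\qquad K=\lceil2(m_0+1)\LL\rceil,\qquad L=\big\lceil\LL^{(2J+1)2^{2^J}}\big\rceil.\end{align}
Note that $2^K\ge(\log X)^{m_0+1}$. Put $z_0=2\cdot12^K$ and $z_2=X^{1/\LL}$, and define
\begin{align}\label{defnu}\nu=\frac{\nu_0+\nu_1+\nu_2}{3},\qquad\nu_i(n)=\prod_{z_0<p<z_i}\Big(1-\frac1p\Big)^{-1}1_{p\nmid n}.\end{align}
Thus $\nu_0=1$. As $\log z_0\ll\LL$, Mertens' theorem gives
\begin{align}\label{majorant}0\le\Lambda_j,\Lambda_j^\sharp\ll\LL^2\nu,\qquad\nu\le\log X.\end{align}

Next we construct the rotations. Let $D$ be a product of $K$ distinct primes in $(12^K,z_0)$, none equal to $p_0$. There are $64\cdot2^K\sigma(D)$ pairs $(a,b)\in\OO^2$ with $|a|^2|b|^2=D$. We choose a set $\mathcal C$ of such pairs, and a set $\mathcal G\subseteq\OO$ of quaternions of norm $D$, each lying in a single residue class modulo $M^{2J+1}$, with
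\begin{align}\label{sizes}|\mathcal C|\gg2^K\sigma(D),\qquad|\mathcal G|\gg D.\end{align}
Since $D$ is coprime to $M$, there are $a_0,b_0\in\OO$ of size $O(1)$ such that $a_0a\equiv bgb_0\equiv1\pmod{M^{2J+1}}$ for all $(a,b)\in\mathcal C$ and $g\in\mathcal G$.

A \emph{frame} is a pair $\rho=(A,B)$ of nonzero quaternions. It acts by $\rho(\ell)=A\ell B$. A random frame of height $0$ is $(a_0a,\,bgb_0)$, where $(a,b)\in\mathcal C$ and $g\in\mathcal G$ are uniform and independent. For $1\le h\le2J$, let $t=t(h)$ be the residue of $h$ modulo $J$ in $\{1,\ldots,J\}$. A random frame of height $h$ is formed from $L$ independent random frames $\rho^{(l)}=(A^{(l)},B^{(l)})$ of height $h-1$, called its \emph{children}, and an independent uniform \emph{pointer} $\iota\in\{1,\ldots,L\}$. It is given by
\[A=\Big(\prod_{l<\iota}\rho^{(l)}(\ell_t)\ell_t^{-1}\Big)A^{(\iota)},\qquad B=B^{(\iota)}\prod_{l>\iota}\ell_t^{-1}\rho^{(l)}(\ell_t),\]
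where the products are in increasing order of $l$. Thus
\begin{align}\label{frame}\rho(\ell)=\rho^{(1)}(\ell_t)\,\ell_t^{-1}\cdots\ell_t^{-1}\,\rho^{(\iota)}(\ell)\,\ell_t^{-1}\cdots\ell_t^{-1}\,\rho^{(L)}(\ell_t),\end{align}
and $\rho(\ell_t)$ does not depend on $\iota$. A random frame is always understood to carry with it all the choices made in its construction.

A frame of height $h$ is built from $L^h$ frames of height $0$, which we call its \emph{leaves}. By \eqref{frame}, $\rho(\ell)$ is a product of factors $a_0\,a\ell'b\,g\,b_0$, one for each leaf, in a fixed order and separated by fixed quaternions. Following the pointers leads to one leaf, the \emph{active} leaf, at which $\ell'=\ell$. At every other leaf $\ell'$ is one of the $\ell_j$, determined by the pointers.

Since $|\ell_t|^2$ divides $M$, induction shows that at height $h$ we have
\[A,B\in1+M^{2J+1-h}\OO,\qquad|A|^2|B|^2=(|a_0|^2|b_0|^2D^2)^{L^h}.\]
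Let $\n_1$ be this norm for $h=2J$. Put $\n=\n_1^3$, and let $\mathcal Z$ be the set of all elements of $\OO$ of norm $\n_1^2$. Then
\begin{align}\label{sizen}12^{K^2}\le\n_1\le\n\le\exp(\LL^{O(1)}),\qquad|\mathcal Z|\ge\n_1^2,\qquad\sum_{p\mid\n}p^{-1/2}\ll1.\end{align}
The prime factors of $\n$ are less than $z_0$, do not divide $M$, and differ from $p_0$.

We shall average over the solutions $\vv=(y,\uu)$ of
\begin{align}\label{defF}F(y,\uu):=\n|y|^2+\sum_id_iu_i^2=\kappa N.\end{align}
Let $\sigma_p(U)$ denote the density \eqref{density} for this $F$. For a smooth function $\Phi$ of compact support, put $\Phi^*(y,\uu)=\Phi(\sqrt{\n}\,y/X,\uu/X)$ and
\[\mathfrak J(\Phi)=\int_\R\int_{\R^s}\Phi(\vv)\,e\big(\beta(F_0(\vv)-\kappa NX^{-2})\big)\,d\vv\,d\beta.\]
This is the value at $\kappa NX^{-2}$ of the continuous density of the image of $\Phi\,d\vv$ under $F_0$.

\begin{lemma}\label{lemmacount}
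Suppose that the support and the derivatives of $\Phi$ are bounded independently of $X$. For $d\le X^{1/600}$ and $\mathbf r\in\Z^s$, we have
\[\sum_{\substack{F(\vv)=\kappa N\\ \vv\equiv\mathbf r\ (\mathrm{mod}\ d)}}\Phi^*(\vv)=\frac{X^{s-2}}{\n^2}\Big(\mathfrak J(\Phi)\prod_p\sigma_p(\mathbf r+d\Z_p^s)+O(X^{-1/10})\Big).\]
\end{lemma}
\begin{proof}
This is the classical circle method for a diagonal form. Let $S(\alpha)$ be the sum of $\Phi^*(\vv)e(\alpha F(\vv))$ over $\vv\equiv\mathbf r\pmod d$. Write $\alpha=a/q+\beta$ with $(a,q)=1$, $q\le X$ and $|\beta|\le1/(qX)$, and put $Q=q+qX^2|\beta|$. For an integer $c\ne0$, Weyl's inequality bounds a sum of $e(c\alpha n^2+\theta n)$ over an interval of length $O(X)$ by $O(|c|XQ^{-1/2}\log X)$. We apply this to the seven variables $y,u_1,u_2,u_3$. By partial summation,
\[S(\alpha)\ll(d\n)^{14}X^sQ^{-7/2}(\log X)^7.\]
The set where $Q\le T$ has measure $O(T^2X^{-2})$. So the arcs with $Q>X^{1/10}$ contribute $O((d\n)^{14}X^{s-2-1/7})$.

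On the other arcs, Poisson summation in residue classes modulo $qd$ gives
\[S(\alpha)=\frac{X^s}{\n^2}\cdot\frac1{(qd)^s}\sum_{\substack{\vv\bmod qd\\ \vv\equiv\mathbf r\ (\mathrm{mod}\ d)}}e\Big(\frac{aF(\vv)}q\Big)\cdot\int\Phi(\vv)e(\beta X^2F_0(\vv))\,d\vv+O(1).\]
Indeed, the smooth factor varies on a scale exceeding $qdX^{1/2}$, so the nonzero frequencies are negligible. The normalized complete sum is $O((d\n)^7q^{-7/2})$, and the integral is $O((1+X^2|\beta|)^{-7/2})$. We may therefore complete the singular series and the singular integral with the same error as before. The series equals the product of the densities, and the lemma follows from \eqref{sizen}.
\end{proof}

\begin{lemma}\label{lemmalocal}
Let $p\nmid M$. Put $\epsilon_p=p^{-1/2}$ if $p\mid\n$, and $\epsilon_p=p^{-5/2}$ otherwise. If $U\subseteq\Z_p^s$ is the preimage of an affine subspace of codimension $c\ge0$ modulo $p$, then
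\[\sigma_p(U)=p^{-c}+O(\epsilon_p),\]
with an absolute implied constant. Moreover $\prod_p\sigma_p(\Z_p^s)\asymp1$.
\end{lemma}
\begin{proof}
By orthogonality,
\[\sigma_p(U)=p^{-c}+\sum_{t\ge1}\ \sum_{a\in(\Z/p^t\Z)^\times}\int_Ue\big(a(F(\vv)-\kappa N)/p^t\big)\,d\vv.\]
The function $1_U$ is an average of additive characters with unimodular coefficients. By the evaluation of Gauss sums, each integral is at most $p^{-3t/2}$ in absolute value, and at most $p^{-7t/2}$ if $p\nmid\n$. This proves the first assertion.

For $p\mid M$, the same argument gives $\sigma_p(\Z_p^s)\ll1$. Multiplication of $y$ by a quaternion of norm $\n$ is then an automorphism of $\Z_p^s$ which transforms $F_0$ into $F$. Hence $\sigma_p(\Z_p^s)\gg1$ by Lemma \ref{lemmasmall}. Finally, $\sum_p\epsilon_p\ll1$ by \eqref{sizen}.
\end{proof}

Fix a smooth function $0\le\Phi_1\le1$ which is positive at $\tau(\x_0)$. We take its support so small that $\Phi_1(\vv/X)\ne0$ implies the inequality in \eqref{defP} for every $n=\Psi_j(\vv)$. Fix also a smooth $\Phi_0\ge0$ of compact support which equals $1$ on a ball about the origin containing the support of $\Phi_1$. Since $\nabla f(\x_0)\ne\mathbf0$, we can choose $\eta$ so that $\mathfrak J(\Phi_0)\ge\mathfrak J(\Phi_1)\gg1$. The last two lemmas give
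\begin{align}\label{mass}\sum_{F(\vv)=\kappa N}\Phi_0^*(\vv)\asymp\n^{-2}X^{s-2}.\end{align}

From now on $(y,\uu)$ is a random solution of \eqref{defF}, chosen with probability proportional to $\Phi_0^*$, and $\zeta$ is uniform in $\mathcal Z$. These are independent of each other and of all frames. For $\mu\in\OO$ put
\[n_j(\mu)=\langle\zeta\mu,y\rangle+\bb_j\cdot\uu+Ec_j.\]
With $\rho=(A,B)$ a random frame of height $2J$, we define
\begin{align}\label{defT}\TT(\lambda_1,\ldots,\lambda_J)=\EE\prod_{j=1}^J\lambda_j\big(n_j(\rho(\ell_j))\big).\end{align}
For fixed $\zeta$ and $\rho$, consider the injective linear map $S(y,\uu)=(\overline{\zeta A}\,y\bar B,\uu)$. It has determinant $\n^2$, and by \eqref{adjoint},
\begin{align}\label{mapS}F_0(S(y,\uu))=F(y,\uu),\qquad n_j(\rho(\ell_j))=\Psi_j(S(y,\uu)).\end{align}

\section{Proof of Proposition \ref{propmain} and correlations of the majorant}

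Put $\delta=1/(1000s)$. The following form of the fundamental lemma will be used twice.

\begin{lemma}\label{lemmasieve}
Let $\Phi\ge0$ be as in Lemma \ref{lemmacount}. Let $\mathcal R$ be a set of residue classes modulo $d_0$, where $M\mid d_0$ and $d_0\le Mz_1$. For $p\nmid d_0$, let $\Omega_p\subseteq\Z_p^s$ be the preimage of a union of $O(1)$ affine hyperplanes modulo $p$. Suppose that $\Omega_p$ is empty for $p\ge z_2$ and that $\sigma_p(\Omega_p)\le\frac12\sigma_p(\Z_p^s)$. Then the sum of $\Phi^*$ over the solutions of \eqref{defF} which lie in $\mathcal R$ and avoid every $\Omega_p$ is
\[\frac{X^{s-2}}{\n^2}\Big(\mathfrak J(\Phi)\,\mathfrak S(\mathcal R)\prod_{p\nmid d_0}\sigma_p(\Z_p^s\setminus\Omega_p)\cdot\big(1+O((\log X)^{-\delta})\big)+O(X^{-1/20})\Big),\]
where $\mathfrak S(\mathcal R)=\sum_{\mathbf r\in\mathcal R}\prod_{p\mid d_0}\sigma_p(\mathbf r+d_0\Z_p^s)$.
\end{lemma}
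\begin{proof}
The local densities $\sigma_p(\Omega_p)/\sigma_p(\Z_p^s)$ are $O(1/p+\epsilon_p)$, so the sieve has bounded dimension. We apply \cite[Fundamental Lemma 6.3]{IK} with level $X^\delta=z_2^{\delta\LL}$. The relative error in the main term is $O(e^{-\delta\LL})$. By Lemma \ref{lemmacount}, the remainders contribute $\n^{-2}X^{s-2}$ times
\[O\Big(\sum_{d\le X^\delta}(dd_0)^sX^{-1/10}\Big)=O(X^{-1/20}).\qedhere\]
\end{proof}

\noindent{\it Proof of Proposition \ref{propmain}}. We fix $\zeta$ and $\rho$. Let $d_0=Mq_0$. Let $\mathcal R$ consist of the classes $\vv$ with $S\vv\equiv\vv_*\pmod M$ and, if $q_0>1$, with
\begin{align}\label{signs}\chi(\Psi_j(S\vv)/E)=-1\qquad(1\le j\le k).\end{align}
For $p<z_1$ with $p\nmid d_0$, let $\Omega_p$ be the set on which $p$ divides $\Psi_j(S\vv)$ for some $j\le k$. The other $\Omega_p$ are empty. Since $\bb_j\not\equiv\mathbf0\pmod p$ for $p\nmid M$, Lemma \ref{lemmalocal} shows for all such $p$ that
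\begin{align}\label{units}\sigma_p\{\vv:\ p\nmid\Psi_j(S\vv)\text{ for all }j\le k\}\ge1-k/p-O(k\epsilon_p).\end{align}
For $p\mid M$, the map $S$ is an automorphism of $\Z_p^s$, so the set on which $S\vv\equiv\vv_*\pmod M$ has density $\gg1$ by Lemma \ref{lemmasmall}.

Suppose that $q_0>1$. We claim that every pattern of signs of the Legendre symbols $(\Psi_j(S\vv)/p_0)$, $j\le k$, occurs with $\sigma_{p_0}$-density $\gg1$. The map $S$ is invertible modulo $p_0$. On each hyperplane $\Psi_j=0$ the quadratic part of $F_0$ has rank at least $5$. So $\Psi_j$ vanishes to order one along a geometrically irreducible divisor of the quadric $F_0=\kappa N$, and these divisors are distinct. Hence no nonempty product of the $\Psi_j$ is a square in the geometric function field of the quadric. By the Lang--Weil estimate \cite{LW}, the sum of the Legendre symbol of such a product over the quadric is $O(p_0^{s-3/2})$. Each pattern is therefore taken at $(2^{-k}+o(1))p_0^{s-1}$ nonsingular points. Each of these has density $p_0^{1-s}$, and the claim follows.

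As $p_0\,\|\,q_0$, we can satisfy \eqref{signs} by choosing the class modulo $p_0$ last. In all cases we obtain from \eqref{units} that
\[\mathfrak S(\mathcal R)\prod_{p\nmid d_0}\sigma_p(\Z_p^s\setminus\Omega_p)\gg\prod_{p<z_1}\Big(1-\frac1p\Big)^k.\]
We apply Lemma \ref{lemmasieve} with $\Phi^*(\vv)=\Phi_1(S\vv/X)$. This $\Phi$ is obtained from $\Phi_1$ by an orthogonal transformation of the first four variables. Thus $\Phi\le\Phi_0$ and $\mathfrak J(\Phi)=\mathfrak J(\Phi_1)\gg1$. For every $\vv$ counted we have
\[\prod_{j=1}^J\Lambda_j^\sharp(\Psi_j(S\vv))\ge\prod_{p<z_1}\Big(1-\frac1p\Big)^{-k}.\]
By \eqref{mass}, the average over $(y,\uu)$ is $\gg1$, uniformly in $\zeta$ and $\rho$. \qed

\begin{lemma}\label{lemmaforms}
Let $m\le m_0$, and let $\mu_1,\ldots,\mu_m\in\OO$ be nonzero and pairwise non-proportional, with $|\mu_r|\ll\n$. For any fixed $\zeta$ and any indices $j_1,\ldots,j_m$, we have
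\[\EE_{y,\uu}\prod_{r=1}^m\nu(n_{j_r}(\mu_r))=1+O((\log X)^{-\delta}).\]
\end{lemma}
\begin{proof}
It suffices to treat $\prod_r\nu_{i_r}(n_{j_r}(\mu_r))$ with $i_r\in\{0,1,2\}$. For $p>z_0$, let $m_p$ be the number of $r$ with $p<z_{i_r}$, and let $\Omega_p$ be the union of the corresponding hyperplanes $p\mid n_{j_r}(\mu_r)$. By Lemma \ref{lemmalocal}, the relative density of $\Omega_p$ is $O(1/p)$. It is $m_p/p+O(p^{-2})$ if the $\zeta\mu_r$ are pairwise independent modulo $p$. The other primes divide a nonzero integer of size $\n^{O(1)}$. So there are $\LL^{O(1)}$ of them, and each exceeds $z_0>\log X$. Hence
\[\prod_{p>z_0}\Big(1-\frac1p\Big)^{-m_p}\frac{\sigma_p(\Z_p^s\setminus\Omega_p)}{\sigma_p(\Z_p^s)}=1+O\Big(\frac{\LL^{O(1)}}{\log X}\Big).\]
We now apply Lemma \ref{lemmasieve} with $\Phi=\Phi_0$, $d_0=M$, and $\mathcal R$ the set of all classes.
\end{proof}

\section{Initial step for the Gowers estimate: products of quaternions}

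The set $\mathcal C$ is much larger than the set of products $a\ell_tb$. We first show that two factorizations of the same product are rarely related at any other letter.

\begin{lemma}\label{lemmacell}
Let $(a,b)$ be uniform in $\mathcal C$. Given $(a,b)$, let $(a',b')$ be uniform among the elements of $\mathcal C$ with $a'\ell_tb'=a\ell_tb$. If $i\ne t$ and $i'\ne t$, then $a\ell_ib$ and $a'\ell_{i'}b'$ are proportional with probability $O(2^{-K})$.
\end{lemma}
\begin{proof}
Put $x=a\ell_tb$, $n=|a|^2$ and $n'=|a'|^2$. Since $n$ is coprime to $|\ell_tb|^2$, we have $a\OO=x\OO+n\OO$. So $x$ and $n$ determine $a$ up to the eight units of $\OO$. There are $O(\sigma(D))$ possible values of $x$. By \eqref{sizes},
\[\PP(n=n')\ll\sigma(D)/|\mathcal C|\ll2^{-K}.\]
The law of the two pairs is symmetric, so it remains to consider the case $n\nmid n'$.

Put $v=a^{-1}a'$, $\theta=\ell_i\ell_t^{-1}$ and $\theta'=\ell_{i'}\ell_t^{-1}$. Then $\theta,\theta'\notin\Q$ and
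\[a\ell_ib=a\,\theta\,\ell_tb,\qquad a'\ell_{i'}b'=a\,v\theta'v^{-1}\,\ell_tb.\]
Proportionality means that $v\theta'=c\,\theta v$ with $c=\pm|\theta'|/|\theta|$. The centralizer of $\theta$ is $\Q(\theta)$. Hence $v$, and so also $\gamma=\bar aa'=nv$, lies in one of at most two fixed rational planes. The norm form on each plane is a fixed definite binary form, and $nn'$ has at most $3^K$ divisors. Thus for given $n,n'$ there are $O(3^K)$ possible values of $\gamma$.

Fix $n,n',\gamma$ and a prime $p$ with $p\mid n$ and $p\nmid n'$. Let $\mathcal H$ be the Hurwitz order. Its left ideals are principal, and it has $24\sigma(m)$ elements of each odd norm $m$ (see \cite[Chapter XX]{HW}). Since $a\gamma=na'$, the element $a$ belongs to the left ideal $\{h\in\mathcal H:h\gamma\in p\mathcal H\}$. This ideal contains $p$, and it is proper because $p^2\nmid|\gamma|^2$. Its generator therefore has norm $p$ or $p^2$. As $n$ is squarefree, there are at most $24\sigma(n/p)\le24\cdot12^{-K}\sigma(n)$ choices for $a$.

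We sum over $\gamma$, $n'$, $n$ and $b$. The number of pairs $(a,b)$ which have a partner of this kind is
\[\ll\sum_{n\mid D}2^K\,3^K\,12^{-K}\sigma(n)\sigma(D/n)=\sigma(D).\]
The lemma follows from \eqref{sizes}.
\end{proof}

A \emph{system of height $h$ with $m$ slots} consists of independent random frames $\rho_1,\ldots,\rho_m$ of height $h$ and a random vector $(\theta_0,\ldots,\theta_m)$ of nonzero quaternions which is independent of them. To a word $\ii\in\{1,\ldots,J\}^m$ it assigns the quaternion
\begin{align}\label{defmu}\mu(\ii)=\theta_0\,\rho_1(\ell_{i_1})\,\theta_1\cdots\rho_m(\ell_{i_m})\,\theta_m.\end{align}

Suppose that $h\ge1$, and put $t=t(h)$. We \emph{double} the system as follows. Let $\mathcal F$ be the $\sigma$-algebra which records the $\theta_r$ and all the choices made inside the $mL$ children, with one exception: at the active leaf of each child it records the product $a\ell_tb$ in place of the pair $(a,b)$. It does not record the pointers of $\rho_1,\ldots,\rho_m$ themselves. Conditionally on $\mathcal F$ the frames $\rho_r$ are independent. The value of every child at $\ell_t$ is $\mathcal F$-measurable, and hence so is every $\rho_r(\ell_t)$.

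For each $r$, take two copies $\rho_r^0,\rho_r^1$ of $\rho_r$, all $2m$ copies being independent conditionally on $\mathcal F$. For $\omega\in\{0,1\}^m$, let $\ii^\omega$ be the word of length $2m$ in which $i_r$ is replaced by $(i_r,t)$ if $\omega_r=0$ and by $(t,i_r)$ if $\omega_r=1$. This word determines $\ii$, and it determines $\omega_r$ exactly when $i_r\ne t$. We may therefore define
\[\widetilde\mu(\ii^\omega)=\theta_0\,\rho_1^{\omega_1}(\ell_{i_1})\,\theta_1\cdots\rho_m^{\omega_m}(\ell_{i_m})\,\theta_m.\]
It has the same distribution as $\mu(\ii)$.

\begin{lemma}\label{lemmadouble}
Let $\mathcal E$ be the event that $\rho_r^0$ and $\rho_r^1$ have different pointers for every $r$. Then $\PP(\mathcal E)\ge1-m/L$. Conditionally on $\mathcal E$, there is a system of height $h-1$ with $2m$ slots whose products $\mu'$ have the following property: for every $\ii$, the values $\mu'(\ii^\omega)$ are a permutation of the values $\widetilde\mu(\ii^\omega)$.
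\end{lemma}
\begin{proof}
The $2m$ pointers are uniform and independent of each other and of all other choices, which gives the first assertion. Fix their values $\iota_r^0\ne\iota_r^1$. As new frames we take child $\iota_r^0$ of $\rho_r^0$ and child $\iota_r^1$ of $\rho_r^1$, for each $r$. These come from distinct children of the original system. So they are independent random frames of height $h-1$, independent of the $\theta_r$ and of all the other children.

The two copies of any child have the same value at $\ell_t$. By \eqref{frame}, both $\rho_r^0(\ell)$ and $\rho_r^1(\ell)$ are therefore given by the same product, with the two new frames evaluated at $(\ell,\ell_t)$ in the first case and at $(\ell_t,\ell)$ in the second. We absorb the other factors into the new $\theta$'s. If $\iota_r^0>\iota_r^1$, then the two new frames occur in the opposite order, which merely replaces $\omega_r$ by $1-\omega_r$.
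\end{proof}

The next lemma is not conditional on $\mathcal E$. This will allow us to discard the complement of $\mathcal E$ without losing a power of $\log X$.

\begin{lemma}\label{lemmadistinct}
If $\ii^\omega\ne\mathbf j^{\omega'}$, then $\widetilde\mu(\ii^\omega)$ and $\widetilde\mu(\mathbf j^{\omega'})$ are proportional with probability $O(2^{-K})$.
\end{lemma}
\begin{proof}
Condition on the pointers at all heights, and expand both products over the $mL^h$ leaves. The $\theta_r$, the separating quaternions and the elements $g\in\mathcal G$ are the same in both expansions. The factors $a\ell'b$ can differ only at the active leaf of a child. Say that such a leaf \emph{matches} if the same letter occurs there in both products, and either this letter is $t$ or the same copy of $(a,b)$ is used. At a matching leaf the two factors are equal.

Some leaf does not match. Indeed, by symmetry we may suppose that $i_r\ne t$ and $(i_r,\omega_r)\ne(j_r,\omega_r')$ for some $r$, and then the active leaf of $\rho_r^{\omega_r}$ does not match. Take the first such leaf; its position depends only on the pointers. Let $x$ and $x'$ be its two factors $a\ell'b$. If one letter is $t$, or if the same copy is used, then $x=a\ell_ib$ and $x'=a\ell_{i'}b$ with the same $(a,b)$ and with $i\ne i'$. These are not proportional. In the remaining case Lemma \ref{lemmacell} applies. So, outside an event of probability $O(2^{-K})$, we have $\theta:=x'^{-1}x\notin\Q$.

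Now fix everything except the element $g$ at this leaf. The two products are $PxgR$ and $Px'gR'$, where $P,R,R'$ do not involve $g$. They are proportional only if
\[\theta g=c\,gR'R^{-1},\qquad c=\pm|xR|/|x'R'|.\]
For each $c$, the solutions $g$ lie in one plane $\Q(\theta)g_0$. A plane contains $O(D^{1/2})$ elements of $\mathcal G$, since these lie on a circle of radius $D^{1/2}$. By \eqref{sizes}, the probability is $O(D^{-1/2})=O(2^{-K})$.
\end{proof}

\section{Gowers estimate: an application of Cauchy's inequality}

We use the following weighted box inequality, which is a form of the argument in \cite[Section 5]{GT1}.

\begin{lemma}\label{lemmabox}
Let $Z_1,\ldots,Z_m$ be independent conditionally on $\mathcal F$. Let $H,F_r,N_r$ be real functions of $Z_1,\ldots,Z_m$ and of the data in $\mathcal F$. Suppose that $|F_r|\le N_r$, and that $F_r$ and $N_r$ do not depend on $Z_r$. Take conditionally independent copies $Z_r^0,Z_r^1$, and let a superscript $\omega$ denote evaluation at $(Z_r^{\omega_r})_r$. Write $\Omega(I)$ for the set of $\omega\in\{0,1\}^m$ supported on $I$, and $[r]=\{1,\ldots,r\}$. If
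\[\EE\prod_{\omega\in\Omega([r-1])}N_r^\omega\ll1\qquad(1\le r\le m),\]
then
\[\Big|\EE\,H\prod_{r=1}^mF_r\Big|^{2^m}\ll\EE\prod_{\omega\in\Omega([m])}H^\omega\ \prod_{r=1}^m\ \prod_{\omega\in\Omega([m]\setminus\{r\})}N_r^\omega.\]
\end{lemma}
\begin{proof}
For $0\le r\le m$, put
\[I_r=\EE\prod_{\omega\in\Omega([r])}\Big(H^\omega\prod_{i>r}F_i^\omega\Big)\prod_{i\le r}\ \prod_{\omega\in\Omega([r]\setminus\{i\})}N_i^\omega.\]
In $I_{r-1}$ we average first over $Z_r^0$, on which the factors $F_r^\omega$ do not depend. Cauchy's inequality with the weight $\prod_{\omega\in\Omega([r-1])}N_r^\omega$ then gives $I_{r-1}^2\ll I_r$. The lemma follows by iteration.
\end{proof}

After all the other forms have been removed, we shall be left with many copies of a single form. These depend on only five variables. As the rank is at least $7$, the quadric projects to these variables with small multiplicity.

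\begin{lemma}\label{lemmalast}
Let $\lambda=\lambda_{j_0}$ be as in Proposition \ref{propgowers}. Let $1\le m\le m_0$, and let $\mu_1,\ldots,\mu_m\in\OO$ be distinct, with $|\mu_r|^2=\n_1|\ell_{j_0}|^2$. Then
\[\EE_{\zeta,y,\uu}\prod_{r=1}^m\lambda(n_{j_0}(\mu_r))\ll(\log X)^{-1}.\]
\end{lemma}
\begin{proof}
Put $x=\bb_{j_0}\cdot\uu+Ec_{j_0}$, and let $\pi(y,x)$ be the distribution of $(y,x)$. It is supported in a box $\mathcal Y\subseteq\Z^5$ on which $|y|\ll X\n^{-1/2}$ and $|x|\ll X$. The average to be estimated is $\sum\pi(y,x)V(y,x)$, where
\[V(y,x)=\EE_\zeta\prod_{r=1}^m\lambda(x+\langle\zeta\mu_r,y\rangle).\]
Two applications of Cauchy's inequality give
\begin{align}\label{holder}\Big(\sum\pi V\Big)^4\le\sum\pi^2\cdot\sum_{\mathcal Y}V^4.\end{align}

To bound the first factor, we count pairs $\uu,\uu'\ll X$ at which both $\sum d_iu_i^2$ and $\bb_{j_0}\cdot\uu$ agree. We use the classical estimate
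\[\int_0^1\!\!\int_0^1\Big|\sum_{|u|\le U}e(\alpha u^2+\beta u)\Big|^6d\alpha\,d\beta\ll U^3(\log U)^3\]
(see \cite{HuaB}) for the first three coordinates, together with H\"older's inequality, and we treat the other coordinates trivially. This is possible by Lemma \ref{lemmanormal}, and it shows that there are $O(X^{2s-11}(\log X)^3)$ pairs. For each $\uu$ there are $O(X^2\n^{-1}\log X)$ choices of $y$. By \eqref{mass},
\begin{align}\label{pibound}\sum\pi^2\ll\n^3X^{-5}(\log X)^4.\end{align}

We expand $V^4$ as an average over $\zeta_1,\ldots,\zeta_4$. Call $\zeta$ and $\zeta'$ linked if $\zeta\mu_r=\zeta'\mu_{r'}$ for some $r,r'$. Each $\zeta$ is linked to $O(1)$ elements. So there are $O(|\mathcal Z|^2)$ quadruples in which every entry is linked to another entry, and we bound their contribution trivially.

In any other quadruple, one of the $4m$ forms $x+\langle\zeta_i\mu_r,y\rangle$ differs from all the rest. Its coefficients are much smaller than $\mathfrak p$, so modulo $\mathfrak p$ it is proportional to none of the rest, and to none of the five coordinates. We regard the sum as one over $(\Z/\mathfrak p\Z)^5$, and write $1_{\mathcal Y}$ as a product of five functions of one coordinate. There is no wraparound, because $|\zeta\mu_r||y|\ll X$ and $C_1$ is large. We now use the generalized von Neumann inequality (see \cite[Section 2]{GW}): if $L_0$ is not a multiple of any of the linear forms $L_1,\ldots,L_n$ over $\Z/\mathfrak p\Z$, and $|g_i|\le1$ for $i\geq 1$, then
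\[\Big|\EE\prod_{i=0}^ng_i(L_i)\Big|\le\|g_0\|_{U^n}.\]
Together with \eqref{majorant}, this gives
\[\sum_{\mathcal Y}V^4\ll X^5(\log X)^{4m}\big(\n^{-2}|\mathcal Z|^{-2}+\|\lambda\|_{U^{4m+4}}\big).\]
By \eqref{pibound}, the right side of \eqref{holder} is
\[\ll(\log X)^{4m+4}\big(\n_1^{-1}+\n^3\|\lambda\|_{U^{4m+4}}\big).\]
The lemma follows from \eqref{sizen} and \eqref{uniform}.
\end{proof}

\noindent{\it Proof of Proposition \ref{propgowers}}. In the frame $\rho$ of \eqref{defT}, follow the pointers down to height $j_0+J-1$. This expresses $\rho(\ell)$ as $\theta_0\rho_1(\ell)\theta_1$, and gives a system $\mathcal S_0$ of that height with one slot. For $0\le r\le J-2$, let $\mathcal S_{r+1}$ be the system obtained from $\mathcal S_r$ by Lemma \ref{lemmadouble}. Then $\mathcal S_r$ has $2^r$ slots, and the letter used in doubling it is $t_r=t(j_0+J-1-r)$. The letters $t_0,\ldots,t_{J-1}$ are distinct, and $t_{J-1}=j_0$.

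Let $\mathcal W_0$ be the set of the $J$ words of length one, where the word $(j)$ is said to have type $j$. For $0\le r\le J-1$, let $\mathcal W_{r+1}$ be the set of all $\ii^\omega$ with $\ii\in\mathcal W_r$, formed with the letter $t_r$. The word $\ii^\omega$ inherits the type of $\ii$. By \eqref{parameters}, each of these sets has at most $m_0$ elements. Two facts follow by induction.

\smallskip
(a) In $\mathcal W_r$, a word of type $t_r$ contains the letter $t_r$ exactly once, and the other words do not contain it.

(b) The quaternion attached to a word of type $j$, before or after a doubling, is a possible value of $\rho(\ell_j)$. So it lies in $\OO$ and has norm $\n_1|\ell_j|^2$.
\smallskip

Consider the doubling of $\mathcal S_r$. Let $\mathbf N'$ be the product of $\nu(n_j(\widetilde\mu(\ii)))$ over any fixed set of words $\ii\in\mathcal W_{r+1}$, where $j$ is the type of $\ii$. By Lemma \ref{lemmadistinct}, these quaternions are pairwise non-proportional outside an event of probability $O(2^{-K})$. On that event we have $\mathbf N'\le(\log X)^{m_0}$, and otherwise Lemma \ref{lemmaforms} applies. Hence, for every event $\mathcal E'$ which depends only on the doubled system,
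\begin{align}\label{nuaverage}\EE\,1_{\mathcal E'}\mathbf N'=\PP(\mathcal E')+O((\log X)^{-\delta}).\end{align}

Put $\lambda_j^{(r)}=\nu$ if $j\in\{t_0,\ldots,t_{r-1}\}$, and $\lambda_j^{(r)}=\lambda_j$ otherwise. With $\mu$ formed from $\mathcal S_r$, define
\[T_r=\EE\prod_{j=1}^J\ \prod_{\substack{\ii\in\mathcal W_r\\ \text{of type }j}}\lambda_j^{(r)}\big(n_j(\mu(\ii))\big).\]
Thus $T_0=\TT(\lambda_1,\ldots,\lambda_J)$. We claim that
\begin{align}\label{step}|T_r|^{2^{2^r}}\ll|T_{r+1}|+L^{-1}\qquad(0\le r\le J-2).\end{align}

To see this, we apply Lemma \ref{lemmabox} with $m=2^r$ and $Z_i=\rho_i$, adjoining $\zeta,y,\uu$ to $\mathcal F$. Let $F_i$ be the product of the factors whose words have the letter $t_r$ in slot $i$, and let $N_i$ be the same product with $\nu$ in place of $\lambda_{t_r}$. These do not depend on $Z_i$, because $\rho_i(\ell_{t_r})$ is $\mathcal F$-measurable. Let $H$ be the product of the remaining factors. By (a), the $F_i$ account for each factor of type $t_r$ exactly once, and for no other factor. The hypothesis of Lemma \ref{lemmabox} follows from \eqref{nuaverage}. We obtain
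\[|T_r|^{2^m}\ll\EE\prod_{j=1}^J\ \prod_{\substack{\ii\in\mathcal W_{r+1}\\ \text{of type }j}}\lambda_j^{(r+1)}\big(n_j(\widetilde\mu(\ii))\big).\]
By Lemma \ref{lemmadouble}, the event $\mathcal E$ contributes $\PP(\mathcal E)T_{r+1}$. By \eqref{nuaverage}, its complement contributes $O(L^{-1})$. This proves \eqref{step}.

It remains to bound $T_{J-1}$. Write $T_{J-1}=\EE\,\mathbf F\mathbf N$, where $\mathbf F$ is the product of the factors of type $j_0$, and $\mathbf N$ is the product of the others. All the factors of $\mathbf N$ are values of $\nu$. We double once more, now with the letter $j_0$, and apply Lemma \ref{lemmabox} with $H=\mathbf N-1$ and $m=2^{J-1}$. This gives
\[|\EE\,\mathbf F(\mathbf N-1)|^{2^m}\ll\EE\,\mathbf N''\prod_{\omega\in\{0,1\}^m}(\mathbf N^\omega-1),\]
where $\mathbf N''$ is the product of the values of $\nu$ over the words of type $j_0$ in $\mathcal W_J$. By (a), the products $\mathbf N''$ and $\mathbf N^\omega$ involve pairwise disjoint sets of words. On expanding, each term has average $\pm1+O((\log X)^{-\delta})$ by \eqref{nuaverage}, and the main terms cancel. Therefore $\EE\,\mathbf F(\mathbf N-1)\ll L^{-1}$.

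Finally, $\mathcal S_{J-1}$ was obtained from a doubling by conditioning on an event of probability at least $1/2$. By Lemma \ref{lemmadistinct}, the quaternions occurring in $\mathbf F$ are distinct outside an event of probability $O(2^{-K})$. They are independent of $\zeta,y,\uu$. Hence (b) and Lemma \ref{lemmalast} give $\EE\,\mathbf F\ll(\log X)^{-1}$.

We conclude that $T_{J-1}\ll L^{-1}$. By \eqref{step} and \eqref{parameters},
\[T_0\ll L^{-2^{-2^J}}\le\LL^{-2J-1}.\]
This proves Proposition \ref{propgowers}. \qed

\section{Proofs of Theorem \ref{theorem1} and its corollaries}

\noindent{\it Proof of Theorem \ref{theorem1}}. We replace $\Lambda_j$ by $\Lambda_j^\sharp$ one index at a time. The difference between $\TT(\Lambda_1,\ldots,\Lambda_J)$ and $\TT(\Lambda_1^\sharp,\ldots,\Lambda_J^\sharp)$ is then a sum of $k$ values of $\TT$, each with one entry $\Lambda_j-\Lambda_j^\sharp$. By \eqref{diffuniform} and \eqref{majorant}, Proposition \ref{propgowers} applies after every entry is divided by a constant multiple of $\LL^2$. The difference is therefore $O(\LL^{-1})$, and Proposition \ref{propmain} gives
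\[\TT(\Lambda_1,\ldots,\Lambda_J)\gg1.\]
Fix $\zeta$ and $\rho$ for which the average over $(y,\uu)$ is $\gg1$. By \eqref{mass} and \eqref{mapS}, there are
\[\gg\n^{-2}X^{s-2}(\log X)^{-k}\]
distinct vectors $\vv=S(y,\uu)$ such that $F_0(\vv)=\kappa N$, $\Psi_j(\vv)\in P_j$ for all $j$, and $\Psi_j(\vv)/E$ is prime for $j\le k$. By \eqref{recover}, each of them is the image of a vector $\x$ of the required kind. The theorem follows from \eqref{sizen}. \qed

\medskip
\noindent{\it Proof of Corollary \ref{cor1}}. We take $\bxi=\mathbf0$ and $\gamma_j=0$. For (i), choose $\x_0$ with all $\psi_j(\x_0)>0$, and put $X=(N/f(\x_0))^{1/2}$.

For (ii), let $\x_0$ be any nonsingular real zero of $f$ at which no $\psi_j$ vanishes. Such points are Zariski dense in the irreducible cone $f=0$. After changing the signs of some of the $\psi_j+c_j$, the theorem gives points of the required kind with $\x/X$ arbitrarily close to $\x_0$ and $X$ arbitrarily large. Suppose that a polynomial vanishes at all points of the required kind. Its leading homogeneous part then vanishes at every such $\x_0$, and so is divisible by $f$. We subtract a multiple of $f-N$ and use induction on the degree. This shows that the polynomial is divisible by $f-N$. \qed

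\medskip
\noindent{\it Proof of Corollary \ref{cor2}}. Let $s=k-R$, and let $\psi=(\psi_1,\ldots,\psi_k)$ map $\Z^s$ isomorphically onto $\Z^k\cap\ker\mathsf A$. The condition on the row space says that the $\psi_j$ are nonzero and pairwise non-proportional. The form $f=G\circ\psi$ has rank $s\ge7$.

Let $\mathbf c$ be the solution of $\mathsf A\mathbf c=\mathbf m$ which is orthogonal to $\ker\mathsf A$ with respect to $G$. It is a fixed rational linear function of $\mathbf m$. Local solubility implies that $\mathsf A\mathbf p=\mathbf m$ has an integral solution. The integral solutions are then $\mathbf p=\mathbf c+\psi(\x)$ with $\x\in\bxi+\Z^s$, and the same description holds over every $\Z_p$. Here $\bxi$ may be taken from a finite set independent of $\mathbf m$, since $\mathbf c$ has bounded denominators. The quadratic equation becomes
\[f(\x)=N-G(\mathbf c).\]
In the same way, write $\mathbf y_0=(\gamma_1,\ldots,\gamma_k)+\psi(\x_0)$. The hypotheses on $\mathbf y_0$ are exactly \eqref{realcond}, and Theorem \ref{theorem1} completes the proof. \qed

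\end{document}
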